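\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\renewcommand*{\thehyp}{\Alph{hyp}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\chr}{\mathbf 1}
\newcommand{\nn}[1]{\lVert#1\rVert}
\newcommand{\br}[1]{\langle#1\rangle}

\title[Growth of non-decaying Benjamin--Ono solutions]{On the optimal growth of non-decaying solutions\\ of the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

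\begin{abstract}
We determine how fast solutions of the Benjamin--Ono equation on the line can grow when the initial data are bounded but neither decaying nor small. For data in $C^\alpha$ with $\alpha>1$, the amplitude at time $t$ is at most of order $t^{1/(2\alpha)}$. For data that are bounded and analytic in a strip, it is at most of order $\log t$. Both rates are optimal, and so are the corresponding rates for higher H\"older norms. In particular, all derivatives of a solution with smooth bounded data grow more slowly than any power of $t$, whereas solutions of the linearized equation can grow like $t^{1/2}$. The proofs rest on propagation estimates for the spectrum of the Lax operator.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
The Benjamin--Ono equation \cite{Ben,Ono}
\begin{equation}\label{eq:BO}
\partial_tu=\partial_x\big(|D|u-u^2\big),\qquad u(0,\cdot)=u_0,\qquad D=-i\partial_x,
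\end{equation}
describes long internal waves in a deep stratified fluid. For real data that decay or are periodic, its Cauchy problem is well understood \cite{ABFS,Tao,Mol,GKT,KLV}, and conservation laws keep smooth solutions bounded for all times. These laws give no direct information on \emph{non-decaying} data such as $\cos x+\cos(\sqrt2x)$, for which the conserved integrals diverge. Moreover, the group velocity is unbounded, so waves from arbitrarily far away can meet at one point. For the linear equation $\partial_tu=\partial_x|D|u$, this focusing produces amplitudes of order $t^{1/2}$, even from bounded analytic data.

Two basic problems arise for nonlinear dispersive equations with such data. The first is global existence, which underlies Deift's question on almost periodic data \cite{Dei}. The second is to find the \emph{rate of growth} of the solutions. It was raised for nonlinear Schr\"odinger equations by Dodson, Soffer, and Spencer \cite{DSS}.

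The first problem has recently seen much progress, see \cite{KWXZ,Kla} for the cubic Schr\"odinger equation and \cite{KdV} for the Korteweg--de Vries equation. For \eqref{eq:BO}, local solutions with quasi-periodic data were constructed in \cite{AA,Pap}. The work closest to ours is \cite{BO}, which proves global well-posedness for sufficiently smooth non-decaying data, with pointwise bounds that are polynomial in time. To our knowledge, neither a subpolynomial bound nor the true rate was known.

In this paper, we solve the second problem for \eqref{eq:BO}. We prove (Theorems~\ref{thm:holder} and~\ref{thm:analytic})
\begin{equation}\label{eq:rates}
\nn{u(t)}_\infty\lesssim
\begin{cases}
(1+|t|)^{1/(2\alpha)}&\text{if }u_0\in C^\alpha,\ \alpha>1,\\
\log(2+|t|)&\text{if $u_0$ is bounded and analytic in a strip},
\end{cases}
\end{equation}
and we construct solutions which attain these rates up to a constant factor (Theorem~\ref{thm:sharp}). Thus the nonlinearity suppresses dispersive focusing. The picture resembles Bourgain's subpolynomial and logarithmic bounds for Sobolev norms of linear Schr\"odinger flows on the torus \cite{Bou1,Bou2}.

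The rates have a simple heuristic explanation. A wave train of frequency $N$ and amplitude $N^{-\alpha}$ can focus linearly to the height $t^{1/2}N^{1-\alpha}$. By scaling, the linear approximation breaks down at height $N$. The two heights agree for $N=t^{1/(2\alpha)}$. The main task is to show that the lower frequencies, which are strongly nonlinear, cannot build anything taller.

\medskip
Our \emph{method} starts from the periodic Lax pair of G\'erard and Kappeler \cite{GK} and from G\'erard's explicit formula \cite{Ger}. These encode the solution at time $t$ in an isometry $V$. We regard the powers of $V$ as a quantum evolution, in which the frequency variable of $u(t)$ plays the role of time and the Lax operator plays the role of position. At high energy we compare this evolution with an exactly solvable one, using Tao's gauge transform \cite{Tao}, whose relation to the Lax operator was studied in \cite{GKT2}. A correction built from finitely many resolvents removes a first-order error, and this yields the sharp power of $t$. At low energy no comparison is available. There we combine the exact growth of the mean energy with Markov's inequality to exclude trapping. The two steps are analogous to the maximal and minimal velocity estimates of scattering theory \cite{HSS}. All bounds are uniform in the period, so they pass to the line.

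\subsection*{Organization of the paper}
Section~\ref{sec:results} contains the precise statements. We prove the high-energy comparison in Section~\ref{sec:ballistic} and turn it into bounds on periodic solutions in Section~\ref{sec:pointwise}. Section~\ref{sec:appl} applies these results to obtain the main theorems. The appendices contain the Lax pair computation and a stability estimate.

\subsection*{Notation}
\begin{itemize}
\item $\br t=(1+t^2)^{1/2}$. Inner products are antilinear in the first argument.
\item For $\alpha=k+\gamma$ with $k\in\N_0$ and $0<\gamma\le1$, the space $C^\alpha$ consists of the functions on $\R$ with bounded derivatives up to order $k$ whose $k$-th derivative is uniformly $\gamma$-H\"older. Thus $C^1$ means bounded and Lipschitz. We set $\nn f_{C^0}=\nn f_\infty$.
\item We fix an even smooth $\chi\colon\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We set $P_{\le N}=\chi(D/N)$, $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$.
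\item We freely use Jackson's inequality $\nn{P_{>N}f}_\infty\lesssim N^{-\beta}\nn f_{C^\beta}$, and Bernstein's inequality $\nn f_{C^\beta}\lesssim N^\beta\nn f_\infty$ for $f$ with frequencies in $[-2N,2N]$, $N\ge1$.
\item Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ depend only on the parameters $\alpha,\beta,\sigma,M$ below. In particular, they do not depend on $t$ or on a period.
\end{itemize}

\section{Model and main results}\label{sec:results}
\noindent
By a \emph{solution} we mean a real continuous function on $\R^2$ which is bounded on every strip $[-T,T]\times\R$ and satisfies \eqref{eq:BO} in the sense of distributions. This makes sense because $\partial_x|D|$ maps test functions to integrable functions. A solution is \emph{Lipschitz} if $\sup_{|t|\le T}\nn{u(t)}_{C^1}<\infty$ for all $T$. If $u$ is a solution and $\rho>0$, then $\rho u(\rho^2t,\rho x)$ is a solution as well.

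We consider two classes of real-valued initial data.

\begin{hyp}\label{hyp:A}
We have $\nn{u_0}_{C^\alpha}\le M$, where $\alpha>1$ and $M>0$.
\end{hyp}

\begin{hyp}\label{hyp:B}
The function $u_0$ extends holomorphically to the strip $|\operatorname{Im}z|<\sigma$ and satisfies $|u_0|\le M$ there, where $\sigma,M>0$.
\end{hyp}

By Cauchy's estimates, Hypothesis~\ref{hyp:B} implies Hypothesis~\ref{hyp:A} for every $\alpha$, with a different $M$.

\begin{thm}[Growth for H\"older data]\label{thm:holder}
Under Hypothesis~\ref{hyp:A}, equation \eqref{eq:BO} has a solution $u$ such that
\[
\nn{u(t)}_{C^\beta}\le C\br t^{(1+\beta)/(2\alpha)}\qquad\text{for all }t\in\R\text{ and }0\le\beta<\alpha-1,
\]
where $C$ depends only on $\alpha,\beta,M$. If $\alpha>2$, then $u$ is the only Lipschitz solution with initial value $u_0$.
\end{thm}

\begin{thm}[Growth for analytic data]\label{thm:analytic}
Under Hypothesis~\ref{hyp:B}, the unique Lipschitz solution satisfies
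\[
\nn{u(t)}_{C^\beta}\le C\big(\log(2+|t|)\big)^{1+\beta}\qquad\text{for all }t\in\R\text{ and }\beta\ge0,
\]
where $C$ depends only on $\sigma,\beta,M$.
\end{thm}

\begin{rem}
Our contribution is the dependence on $t$. Global existence for smooth bounded data is known from \cite{BO}. We include the short existence and uniqueness arguments to keep the paper self-contained.
\end{rem}

Taking $\alpha$ large in Theorem~\ref{thm:holder} gives the following consequence.

\begin{cor}[Subpolynomial growth]
If $u_0$ and all its derivatives are bounded, then for all $k\in\N_0$ and $\eps>0$ there is a constant $C$ with $\nn{\partial_x^ku(t)}_\infty\le C\br t^\eps$ for all $t\in\R$.
\end{cor}

Our last main result shows that none of the rates in the two theorems can be improved, even for small data.

\begin{thm}[Optimality]\label{thm:sharp}
Fix the parameters in Hypothesis~\ref{hyp:A} or in Hypothesis~\ref{hyp:B}, and let $r(t)=t^{1/(2\alpha)}$ or $r(t)=\log t$, respectively. There are $t_0>1$ and constants $c_\beta>0$ with the following properties.
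\begin{enumerate}
\item[(i)] For every $t\ge t_0$ there is a smooth periodic solution whose initial value satisfies the hypothesis and for which
\begin{equation}\label{eq:lower}
\nn{u(t)}_{C^\beta}\ge c_\beta\,r(t)^{1+\beta}\qquad\text{for all }\beta\ge0.
\end{equation}
\item[(ii)] In the analytic case, and in the H\"older case with $\alpha>2$, there is a single datum satisfying the hypothesis whose Lipschitz solution obeys \eqref{eq:lower} for all $t\ge t_0$.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem~\ref{thm:analytic} covers all analytic quasi-periodic data, of any size and with any frequencies. Theorem~\ref{thm:sharp} concerns the full classes above. It does not assert that a given quasi-periodic solution grows.
\end{rem}

\section{From the Lax Pair to Ballistic Motion at High Energy}\label{sec:ballistic}
\noindent
In this section and the next, $u_0$ is smooth, has period $2\pi/\omega$ with $0<\omega\le1$, and satisfies Hypothesis~\ref{hyp:A} with $M\ge1$. Such data have global smooth periodic solutions \cite{ABFS,Mol}. We fix $t\in\R$.

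Let $\cH$ be the periodic $L^2$-space, normalized by $\nn1=1$. Set $\Pi=\chr_{D\ge0}$, $\Pi^\perp=1-\Pi$ and $\cH_+=\Pi\cH$. Let $S$ be multiplication by $e^{i\omega x}$. It is unitary on $\cH$ and isometric on $\cH_+$. On $\cH_+$ we define the Toeplitz operator $T_vf=\Pi(vf)$ and the Lax operator $L_v=D-T_v$. We abbreviate $L=L_{u_0}$, so that $L\ge-M$.

The only input from integrability is the following form of G\'erard's formula \cite{GK,Ger}. Its proof is recalled in Appendix~\ref{app:lax}.

\begin{lem}\label{lem:lax}
There is a unitary operator $W$ on $\cH_+$ such that
\[
W^*L_{u(t)}W=L,\qquad W1=1,\qquad W^*SW=V\coloneqq Se^{-it\omega(2L+\omega)}.
\]
In particular, $\Pi u(t)=W\Pi u_0$.
\end{lem}

We compare $L$ and $V$ with their counterparts on all of $\cH$,
\[
K\coloneqq D-u_0,\qquad Y\coloneqq Se^{-it\omega(2K+\omega)}.
\]
We call the spectral variable of $K$ the energy and write $E_a=\chr_{K\ge a}$ and $E_a^\perp=1-E_a$. Since $KS=S(K+\omega)$, the unitary $Y$ raises the energy by exactly $\omega$. For $V$ this is true on average:
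\begin{equation}\label{eq:cov}
YE_a=E_{a+\omega}Y,\qquad V^*LV=L+\omega.
\end{equation}
The difference between $L$ and $K$ is measured by
\[
\Gamma\coloneqq L\Pi-\Pi K=\Pi u_0\Pi^\perp\qquad\text{and}\qquad\eta(a)\coloneqq\nn{\Pi^\perp E_a}.
\]

\begin{lem}\label{lem:static}
For all $b\in\R$ and $a>0$,
\begin{align}
\nn{E_{b+a}\chr_{D<b}}+\nn{E_b^\perp\chr_{D\ge b+a}}&\lesssim a^{-\alpha-1},\label{eq:loc}\\
\nn{E_a\Gamma}+\nn{\chr_{L\ge a}\Gamma}&\lesssim a^{-\alpha}.\label{eq:Gamma}
\end{align}
In particular, $\eta(a)\lesssim a^{-\alpha-1}$. Under Hypothesis~\ref{hyp:B}, we also have $\eta(a)\lesssim e^{-\sigma a/2}$.
\end{lem}

\begin{proof}
We may assume $a\ge4M$. Let $m$ be the mean of $u_0$, let $\Phi$ be the primitive of $u_0-m$ with mean zero, and set $G=e^{-i\Phi}$. Then
\begin{equation}\label{eq:gauge}
K=\overline G(D-m)G,\qquad E_b=\overline G\,\chr_{D\ge b+m}\,G.
\end{equation}
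From $|G|=1$ and $G'=-i(u_0-m)G$ we get $\nn G_{C^{\alpha+1}}\lesssim1$. Multiplication by $P_{\le a/4}G$ changes frequencies by at most $a/2$, and $|m|\le a/4$. Hence both norms in \eqref{eq:loc} are at most $\nn{P_{>a/4}G}_\infty\lesssim a^{-\alpha-1}$.

Under Hypothesis~\ref{hyp:B}, we have $|G|\le e^{2M\sigma}$ in the strip. For $y=\sigma/2$, the operator $e^{yD}Ge^{-yD}$ is multiplication by $G(\cdot-iy)$. Therefore $\eta(a)=\nn{\chr_{D\ge a+m}G\Pi^\perp}\le e^{-y(a+m)}e^{2M\sigma}$.

The first bound in \eqref{eq:Gamma} follows from \eqref{eq:loc} and
\[
E_a\Gamma=E_a\chr_{D<a/2}\Gamma+E_a\chr_{D\ge a/2}(P_{>a/4}u_0)\Pi^\perp.
\]
For the second, let $X=\chr_{L\ge2a}\Pi E_a^\perp$. Then $LX-XK=\chr_{L\ge2a}\Gamma E_a^\perp$, so
\[
X=\int_0^\infty e^{-yL}\chr_{L\ge2a}\,\Gamma\,E_a^\perp e^{yK}\,dy,\qquad\nn X\le a^{-1}\nn{\chr_{L\ge2a}\Gamma}.
\]
We also have $\nn{\chr_{L\ge2a}\Gamma}\le\nn{E_a\Gamma}+M\nn X$. The last term can be absorbed because $M/a\le1/4$.
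\end{proof}

Next, we show that resolvents of $L$ are shifted by $S$ up to a positive error of rank one. For $\kappa\ge2M$, let
\[
R_\kappa\coloneqq(L+\kappa)^{-1}\Pi,\qquad w_\kappa\coloneqq\br{1,R_\kappa1}^{-1/2}R_\kappa1.
\]
We have $0\le R_\kappa\le2/\kappa$, and the definition of $\Gamma$ gives
\begin{equation}\label{eq:RK}
R_\kappa(K+\kappa)=\Pi-R_\kappa\Gamma,\qquad(K+\kappa)R_\kappa=\Pi-\Gamma^*R_\kappa.
\end{equation}

\begin{lem}\label{lem:rankone}
For $\kappa\ge2M$,
\begin{equation}\label{eq:schur}
R_\kappa=SR_{\kappa+\omega}S^{-1}+|w_\kappa\rangle\langle w_\kappa|.
\end{equation}
If $n\omega\le\kappa$, then for all complex numbers $c_0,\dots,c_{n-1}$,
\begin{equation}\label{eq:frame}
\Big\lVert\sum_{j<n}c_jV^jw_\kappa\Big\rVert^2\le\frac6\kappa\sum_{j<n}|c_j|^2.
\end{equation}
\end{lem}

\begin{proof}
Both sides of \eqref{eq:schur} vanish on $\Pi^\perp\cH$, and both map $1$ to $R_\kappa1$. Since $\br{w_\kappa,1}\ne0$, it remains to consider $f\in\cH_+$ orthogonal to $w_\kappa$. Then $R_\kappa f\perp1$, so $R_\kappa f=Sg$ with $g$ in the domain of $L$. Hence
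\[
\Pi S^{-1}f=\Pi S^{-1}(K+\kappa)Sg=(L+\kappa+\omega)g,
\]
and the right side of \eqref{eq:schur} also maps $f$ to $Sg$.

On $\cH_+$ we have $SR_{\kappa+\omega}S^{-1}=VR_{\kappa+\omega}V^*$. Thus $|w_\kappa\rangle\langle w_\kappa|\le R_\kappa-VR_\kappa V^*+4\omega/\kappa^2$. Conjugating with $V^j$ and summing gives $\sum_{j<n}|V^jw_\kappa\rangle\langle V^jw_\kappa|\le6/\kappa$, which is equivalent to \eqref{eq:frame}.
\end{proof}

We can now prove the central estimate. A direct Duhamel argument would lose a full factor $|t|$ in it. We avoid this loss by replacing $\Pi$ with a better intertwiner $J$ of $K$ and $L$.

\begin{prop}\label{prop:window}
If $a\ge2M$ and $0\le n\omega\le a$, then
\[
\nn{(V^n\Pi-Y^n)\chr_{a\le K<2a}}\lesssim\big(\br t\,a^{1-\alpha}\eta(a)\big)^{1/2}.
\]
\end{prop}

\begin{proof}
Write $\eta=\eta(a)$ and $F=\chr_{a\le K\le3a}$. Since $\Gamma=\Gamma\Pi^\perp$, Lemma~\ref{lem:static} gives
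\begin{equation}\label{eq:small}
\nn{\Pi^\perp F}+\nn{\Gamma F}\lesssim\eta,\qquad\nn{F\Gamma F}\lesssim a^{-\alpha}\eta,\qquad a\eta\lesssim a^{-\alpha}.
\end{equation}

\emph{Step 1: The intertwiner.} Fix an integer $k>\alpha+1$ and define
\[
\psi(\mu)\coloneqq\frac{\mu^{k-1}}{\prod_{l=1}^k(\mu+la)}=\sum_{l=1}^k\frac{b_l}{\mu+la},\qquad g_l(\mu)\coloneqq\frac{b_l}{(\mu+la)\psi(\mu)}.
\]
By homogeneity, the real numbers $b_l$ do not depend on $a$. On $[a,4a]$ we have $\sum_lg_l=1$ and $|g_l|+a|g_l'|+(a\psi)^{-1}\lesssim1$. For $0\le\delta\le\omega$, let $K_\delta=K+\delta$ and
\begin{align*}
J_\delta&\coloneqq\psi(L+\delta)\,\Pi\,\psi(K_\delta)^{-1}F,\\
A_{l,\delta}&\coloneqq b_l^2\,F\psi(K_\delta)^{-1}\big(R_{la+\delta}-(K_\delta+la)^{-1}\big)\psi(K_\delta)^{-1}F.
\end{align*}
Here functions of $K_\delta$ are only applied on the range of $F$. Inserting $b_l\psi(K_\delta)^{-1}=(K_\delta+la)g_l(K_\delta)$ and using \eqref{eq:RK}, we obtain
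\begin{align*}
J_\delta&=\Pi F-\sum_lR_{la+\delta}\,\Gamma F\,g_l(K_\delta),\\
A_{l,\delta}&=g_l(K_\delta)F\big(\Gamma^*R_{la+\delta}\Gamma-\Gamma-(K_\delta+la)\Pi^\perp\big)Fg_l(K_\delta).
\end{align*}
We estimate these expressions with \eqref{eq:small}. A derivative in $\delta$ gains a factor $1/a$ in each term. With $J=J_0$ and $A_l=A_{l,0}$, this yields
\begin{equation}\label{eq:JA}
\begin{aligned}
\nn{J-F}&\lesssim\eta,&\nn{J_\omega-J}&\lesssim\omega a^{-1}\eta,\\
\nn{A_l}&\lesssim a^{-\alpha}\eta,\qquad&\nn{A_{l,\omega}-A_l}&\lesssim\omega a^{-\alpha-1}\eta.
\end{aligned}
\end{equation}

\emph{Step 2: Commutators.} We claim that
\begin{equation}\label{eq:comm}
\nn{LJ-JK}\lesssim a^{-\alpha}\eta,\qquad\nn{[K,A_l]}\lesssim a^{1-\alpha}\eta.
\end{equation}
For $\mu\ge-M$ we have $|\psi(\mu)|\lesssim a^{-1}\min\{1,|\mu|/a\}^{k-1}$. We split the spectrum of $L$ dyadically and use \eqref{eq:Gamma} and $k-1>\alpha$ to get
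\[
\nn{\psi(L)\Gamma}\lesssim a^{-1}\sum_{j\ge0}\min\{1,2^j/a\}^{k-1}2^{-j\alpha}\lesssim a^{-\alpha-1}.
\]
Since $LJ-JK=\psi(L)\Gamma\,\Pi^\perp F\,\psi(K)^{-1}$, the first bound follows.

For the second, let $\kappa=la$. By \eqref{eq:RK}, we have $[K,R_\kappa]=R_\kappa\Gamma-(R_\kappa\Gamma)^*$ and
\[
FR_\kappa\Gamma F=(K+\kappa)^{-1}F(\Gamma-\Gamma^*R_\kappa\Gamma)F=O(a^{-\alpha-1}\eta).
\]
The two factors $\psi(K)^{-1}$ in $A_l$ contribute $O(a^2)$. This proves \eqref{eq:comm}.

\emph{Step 3: One step of the evolution.} Let $h$ be a unit vector in the range of $\chr_{a\le K<2a}$ and let $h_j=Y^jh$. For $0\le j<n$, set
\[
h_j'\coloneqq S^{-1}h_{j+1}=e^{-it\omega(2K+\omega)}h_j,\qquad c_{l,j}\coloneqq b_l\br{w_{la},\psi(K)^{-1}h_{j+1}}.
\]
By \eqref{eq:cov}, the vectors $h_j$, $h_j'$ and $h_{j+1}$ lie in the range of $F$. From \eqref{eq:schur} and $S^{-1}KS=K_\omega$ we get the exact identities
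\begin{align}
Jh_{j+1}&=SJ_\omega h_j'+\sum_lc_{l,j}w_{la},\label{eq:step}\\
|c_{l,j}|^2&=\br{h_{j+1},A_lh_{j+1}}-\br{h_j',A_{l,\omega}h_j'}.\label{eq:c}
\end{align}
In \eqref{eq:c}, the two terms containing $(K_\delta+la)^{-1}$ cancel each other. Duhamel's formula, \eqref{eq:JA} and \eqref{eq:comm} give
\begin{align*}
SJ_\omega h_j'&=VJh_j+O\big(\omega a^{-1}\eta+\omega|t|a^{-\alpha}\eta\big),\\
\br{h_j',A_{l,\omega}h_j'}&=\br{h_j,A_lh_j}+O\big(\omega\br ta^{1-\alpha}\eta\big).
\end{align*}

\emph{Step 4: Summation.} Put $\theta=(\br ta^{1-\alpha}\eta)^{1/2}$. The sum of \eqref{eq:c} over $j$ telescopes up to the errors just found. Since $n\omega\le a$, we obtain $\sum_j|c_{l,j}|^2\lesssim a\theta^2$. Iterating \eqref{eq:step} and applying \eqref{eq:frame}, we find
\[
\nn{Jh_n-V^nJh}\lesssim\eta+\theta^2+\sum_l\Big\lVert\sum_{j<n}c_{l,j}V^{n-1-j}w_{la}\Big\rVert\lesssim\eta+\theta^2+\theta.
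\]
By \eqref{eq:JA}, the same bound holds for $\nn{Y^nh-V^n\Pi h}$. This norm is also at most $2$, and $\eta\lesssim\theta$ by \eqref{eq:small}. Hence it is $O(\theta)$.
\end{proof}

\begin{cor}[Ballistic motion]\label{cor:ballistic}
There is $\lambda\ge2M$ with $\lambda\lesssim\br t^{1/(2\alpha)}$ such that
\begin{equation}\label{eq:ballistic}
\nn{(V^n\Pi-Y^n)E_a}\le\eps(a)\coloneqq(\lambda/a)^\alpha\qquad\text{for all }a\ge\lambda,\ n\in\N_0,
\end{equation}
and such that the left side of \eqref{eq:loc} is at most $\eps(a)$ for $a\ge\lambda$. Under Hypothesis~\ref{hyp:B}, we can take $\lambda\lesssim\log(2+|t|)$, for any fixed $\alpha>1$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:static}, the bound in Proposition~\ref{prop:window} is $O((\lambda_0/a)^\alpha)$ for $a\ge\lambda_0\coloneqq2M\br t^{1/(2\alpha)}$. Under Hypothesis~\ref{hyp:B}, the same holds with $\lambda_0\coloneqq2M+4\sigma^{-1}\log\br t$, because then $\br t\eta(a)\lesssim e^{-\sigma a/4}$.

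If $n>p\coloneqq\lfloor a/\omega\rfloor$, we write
\[
V^n\Pi-Y^n=V^{n-p}\Pi(V^p\Pi-Y^p)+(V^{n-p}\Pi-Y^{n-p})Y^p.
\]
The operator $Y^p$ moves the energy window $[a,2a)$ into $[a',2a')$, where $a'=a+p\omega\ge3a/2$. Iteration produces a geometric series, so the bound $O((\lambda_0/a)^\alpha)$ holds for all $n$. We sum it over the windows $[2^ja,2^{j+1}a)$ and take $\lambda=C\lambda_0$ with $C$ large.
\end{proof}

\section{From Ballistic Motion to Pointwise Bounds}\label{sec:pointwise}
\noindent
We now show that frequency at time $t$ and energy at time $0$ are comparable above the scale $\lambda$. For $s\in\omega\N$, define
\[
V_s\coloneqq V^{s/\omega}\Pi,\qquad Y_s\coloneqq Y^{s/\omega},\qquad Q_s\coloneqq\chr_{0\le D<s},\qquad Z_s\coloneqq W^*Q_sW\Pi=\Pi-V_sV_s^*.
\]
Thus $W$ maps the range of $Z_s$ to the frequencies below $s$, and the range of $V_s$ to the remaining frequencies.

\begin{lem}\label{lem:max}
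Let $a\ge\lambda$, $s\in\omega\N$ and $g\in\cH_+$. Then
\begin{align}
\nn{E_{s+a}Z_s}&\le\eps(a),\label{eq:max1}\\
\nn{E_{s+a}V_sg}&\le\nn{E_ag}+\eps(a)\nn g,\label{eq:max2}\\
\nn{E_{s+a}^\perp V_sE_a}&\le\eps(a).\label{eq:max3}
\end{align}
\end{lem}

\begin{proof}
We have $E_{s+a}=Y_sE_aY_s^*$, $Z_sV_s=0$ and $V_s^*V_s=\Pi$. Therefore
\begin{gather*}
Z_sE_{s+a}=Z_s(Y_s-V_s)E_aY_s^*,\qquad E_{s+a}^\perp V_sE_a=E_{s+a}^\perp(V_s-Y_s)E_a,\\
Y_s^*E_{s+a}V_sg=E_ag+E_a(Y_s-V_s)^*V_sg.
\end{gather*}
All three claims now follow from \eqref{eq:ballistic}.
\end{proof}

Corollary~\ref{cor:ballistic} says nothing about vectors of low energy. The next lemma shows that they cannot stay at low energy.

\begin{lem}[Absence of trapping]\label{lem:min}
There is $\Lambda\in\omega\N$ with $4\lambda\le\Lambda\lesssim\lambda$ such that
\[
\nn{E_{s/4}^\perp V_s}\lesssim\eps(s)\qquad\text{for all }s=2^j\Lambda,\ j\in\N_0.
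\]
\end{lem}

\begin{proof}
We first prove that, for $b\ge\lambda$ and $s\in\omega\N$,
\begin{equation}\label{eq:markov}
\nn{E_{s/2}^\perp V_s}\le(32b/s)^{1/2}+2\eps(b).
\end{equation}
Let $f\in\cH_+$ be a unit vector and $g=\chr_{D<2b}f$. By \eqref{eq:loc} we have $\nn{E_b^\perp(f-g)}\le\eps(b)$. Together with \eqref{eq:max3}, this gives $\nn{E_{s/2}^\perp V_s(f-g)}\le2\eps(b)$.

Let $\nu$ be the spectral measure of $K$ in the smooth vector $V_sg\in\cH_+$. Its mass is at most $1$. The forms of $K$ and $L$ agree on $\cH_+$, so \eqref{eq:cov} gives
\[
\int(s-\mu)\,d\nu(\mu)=-\br{g,Lg}\le M\le b.
\]
For $a\ge3b$, the bounds \eqref{eq:max2} and \eqref{eq:loc} yield $\nu([s+a,\infty))^{1/2}\le\eps(a-2b)+\eps(a)\le2\eps(a/3)$. Hence
\[
\int(\mu-s-3b)_+\,d\nu(\mu)\le4\int_{3b}^\infty\eps(a/3)^2\,da\le12b.
\]
Markov's inequality now gives
\[
\frac s2\,\nu\big((-\infty,s/2)\big)\le\int(s+3b-\mu)_+\,d\nu=\int(s+3b-\mu)\,d\nu+\int(\mu-s-3b)_+\,d\nu\le16b.
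\]
This proves \eqref{eq:markov}.

Take $b=C\lambda$ with $C$ large, and then $\Lambda\in\omega\N$ within distance $1$ of a large multiple of $b$. In this way the right side of \eqref{eq:markov} is at most $2^{-\alpha-1}$ for all $s\ge\Lambda$. Let $q(s)=\nn{E_{s/4}^\perp V_s}$. From $V_{2s}=V_s(E_{s/4}^\perp+E_{s/4})V_s$ and \eqref{eq:max3} we get
\[
q(2s)\le2^{-\alpha-1}q(s)+\eps(s/4),\qquad\text{that is,}\qquad(2s)^\alpha q(2s)\le\tfrac12s^\alpha q(s)+(8\lambda)^\alpha.
\]
Since $q(\Lambda)\le1$, induction gives $s^\alpha q(s)\le\Lambda^\alpha+2(8\lambda)^\alpha$ for $s=2^j\Lambda$.
\end{proof}

It remains to read off the solution from its Lax operator.

\begin{prop}\label{prop:apriori}
For $0\le\beta<\alpha-1$, we have $\nn{u(t)}_{C^\beta}\lesssim\lambda^{1+\beta}$.
\end{prop}

\begin{proof}
Let $s=2^j\Lambda$ and let $f$ be a unit vector in the range of $Z_s$. For $c\ge2s$, we have $\nn{E_cf}\le\eps(c/2)$ by \eqref{eq:max1} and $\nn{E_{-c}^\perp f}\le\eps(c)$ by \eqref{eq:loc}. Since $\alpha>1$, it follows that
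\begin{align*}
\nn{KE_{2s}f}^2&=4s^2\nn{E_{2s}f}^2+\int_{2s}^\infty2c\,\nn{E_cf}^2\,dc\lesssim s^2\eps(s)^2,\\
\nn{KE_{2s}^\perp f}^2&\le4s^2+\int_{2s}^\infty2c\,\nn{E_{-c}^\perp f}^2\,dc\lesssim s^2.
\end{align*}
By Lemma~\ref{lem:lax}, we have $T_{u(t)}=D-W\Pi KW^*$. Moreover, $D$ commutes with the projections $Q_s$. Using Lemma~\ref{lem:min} at $8s$, we conclude that
\begin{align}
\nn{T_{u(t)}Q_s}&\le s+\nn{KZ_s}\lesssim s,\label{eq:block1}\\
\nn{(\Pi-Q_{8s})T_{u(t)}Q_s}&\le\nn{V_{8s}^*E_{2s}^\perp}\,\nn{KZ_s}+\nn{KE_{2s}Z_s}\lesssim s\,\eps(s).\label{eq:block2}
\end{align}

To convert these into pointwise bounds, let $I,I'\subset\omega\N_0$ be finite and non-empty. For $y\in\R$, set $f_I(x)=\sum_{\xi\in I}e^{i\xi(x-y)}$. Then
\[
\frac{\br{f_{I'},T_{u(t)}f_I}}{|I|}=\big(p(D)u(t)\big)(y),\qquad p(\xi)\coloneqq\frac{|(I+\xi)\cap I'|}{|I|}.
\]
Hence $\nn{p(D)u(t)}_\infty\le(|I'|/|I|)^{1/2}\nn{\chr_{D\in I'}T_{u(t)}\chr_{D\in I}}$. We make two choices, always intersecting intervals with $\omega\Z$.

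For $I=[16\Lambda,32\Lambda)$ and $I'=[0,48\Lambda)$, we have $p=1$ on $[-16\Lambda,16\Lambda]$. Thus $P_{\le8\Lambda}=P_{\le8\Lambda}p(D)$, and \eqref{eq:block1} gives $\nn{P_{\le8\Lambda}u(t)}_\infty\lesssim\Lambda$.

For $I=[0,s)$ and $I'=[8s,33s)$, we have $p=1$ on $[8s,32s]$. Thus $P_{16s}u(t)=2\operatorname{Re}\big(\Pi P_{16s}\,p(D)u(t)\big)$. The convolution kernel of $\Pi P_{16s}$ on $\R$ has an $L^1$-norm independent of $s$, so \eqref{eq:block2} gives $\nn{P_{16s}u(t)}_\infty\lesssim s\,\eps(s)$.

By Bernstein's inequality,
\[
\nn{u(t)}_{C^\beta}\lesssim\Lambda^{1+\beta}+\sum_{j\ge0}(2^j\Lambda)^{1+\beta}2^{-j\alpha}\lesssim\lambda^{1+\beta}.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Non-Periodic Data}
Since Proposition~\ref{prop:apriori} is uniform in the period, the upper bounds follow by compactness.

\begin{proof}[\textbf{Proof of Theorems~\ref{thm:holder} and~\ref{thm:analytic}}]
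Let $g_n(x)=e^{-x^2/n^2}u_0(x)$ and
\[
u_{0,n}\coloneqq P_{\le n}\sum_{j\in\Z}g_n(\cdot+10n^2j).
\]
These functions are real, smooth and periodic, and they converge to $u_0$ locally uniformly. They satisfy the same hypothesis as $u_0$, with $M$ multiplied by a constant independent of $n$. By Proposition~\ref{prop:apriori} and Corollary~\ref{cor:ballistic}, their solutions $u_n$ obey the asserted bounds uniformly in $n$. In the analytic case we choose $\alpha=\beta+2$ for this purpose.

Fix $T>0$. On $[-T,T]\times\R$, the bound with some $\beta>0$ shows that $P_{>N}u_n\to0$ as $N\to\infty$, uniformly in $n$. For fixed $N$, equation \eqref{eq:BO} bounds $\partial_tP_{\le N}u_n$, because $\partial_x|D|P_{\le N}$ and $\partial_xP_{\le N}$ have integrable kernels. Hence $(u_n)$ is equicontinuous on this strip. A subsequence therefore converges locally uniformly on $\R^2$. The limit is a solution by dominated convergence, and it inherits the bounds.

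If $\alpha>2$ or Hypothesis~\ref{hyp:B} holds, the limit is Lipschitz. Uniqueness then follows from Lemma~\ref{lem:stable}.
\end{proof}

\subsection{Focusing Solutions}
Corollary~\ref{cor:ballistic} also shows that a weak wave train focuses as the linear theory predicts, until its height is a small fixed multiple of its frequency.

\begin{lem}\label{lem:focus}
There are $c_0,c_1,T_0>0$ such that, for every $T\ge T_0$, there is a smooth periodic solution $v$ whose initial value has frequencies in $[-2,2]$ and which satisfies
\[
\nn{v(0)}_\infty\le T^{-1/2},\qquad\nn{P_{>c_0}v(T)}_\infty\ge c_1.
\]
\end{lem}

\begin{proof}
Implicit constants in this proof are absolute. Let $\theta>0$ be a small constant and define
\[
a=(T/\theta^2)^{1/6},\qquad t=T/a^2=\theta^2a^4,\qquad N=\lceil T\rceil,\qquad\omega=a/N,\qquad\delta=\theta a^{-2}.
\]
For large $T$, we have $a,t\ge1$ and $\omega\le1$. Let
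\[
h(x)=\delta N^{-1/2}\sum_{n=N}^{2N-1}e^{i(n\omega x-tn^2\omega^2)},\qquad u_0=h+\overline h,
\]
so that $\Pi u_0=h$ and $\nn h=\delta$. We have $t\omega^2\in[1/(2N),1/N]$. Van der Corput's second derivative test \cite[Chapter~V]{Zyg} bounds a sum of $N$ terms $e^{i\phi(n)}$ with constant $|\phi''|=\gamma>0$ by $O(N\gamma^{1/2}+\gamma^{-1/2})$. Therefore $\nn h_\infty\lesssim\delta$. The frequencies of $h$ lie in $[a,2a)$, so $\nn{u_0}_{C^2}\lesssim\theta$. For the same reason, the gauge in \eqref{eq:gauge} satisfies $m=0$ and $\nn{G-1}_\infty\le\nn\Phi_\infty\lesssim\delta/a\le\theta$.

For small $\theta$, Corollary~\ref{cor:ballistic} applies with $\alpha=2$ and $M=1$. It gives $\lambda\lesssim\theta^{1/2}a$, hence $a\ge\lambda$ and $\eps(a)\lesssim\theta$. By \eqref{eq:gauge}, the vector $\overline Gh$ lies in the range of $E_a$, and $Y^n=\overline Ge^{-itD^2}S^ne^{itD^2}G$. Let $f=\Pi u(t)=Wh$. For $0\le n\le N$, we obtain
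\[
\br{f,S^nf}=\br{h,V^nh}=\br{e^{itD^2}h,S^ne^{itD^2}h}+O(\theta\delta^2)=\delta^2\Big(1-\frac nN+O(\theta)\Big).
\]
These numbers are Fourier coefficients of $|f|^2$. For small $\theta$, Parseval's identity thus gives $\nn f_{L^4}^4\gtrsim N\delta^4$, where $L^p$-norms are normalized averages over a period. By the theorem of M.~Riesz \cite[Chapter~VII]{Zyg}, $\Pi$ is bounded on $L^4$. Hence $\nn{u(t)}_{L^4}\gtrsim N^{1/4}\delta$.

On the other hand, $\nn{u(t)}_{L^2}\le2\nn f_{L^2}=2\delta$. The function $P_{\le c_0a}u(t)$ has at most $4c_0N+1$ Fourier modes, so its $L^4$-norm is at most $2(4c_0N+1)^{1/4}\delta$. For small $c_0$ and large $N$, we conclude that $\nn{P_{>c_0a}u(t)}_{L^4}\gtrsim N^{1/4}\delta$. The inequality $\nn g_{L^4}^2\le\nn g_\infty\nn g_{L^2}$ now gives
\[
\nn{P_{>c_0a}u(t)}_\infty\gtrsim N^{1/2}\delta\ge\theta^2a.
\]
Finally, set $v(s,x)=a^{-1}u(s/a^2,x/a)$. Then $\nn{P_{>c_0}v(T)}_\infty\gtrsim\theta^2$ and $\nn{v(0)}_\infty\lesssim\theta^2T^{-1/2}$. Fixing $\theta$ small enough completes the proof.
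\end{proof}

\subsection{Solutions of Maximal Growth}
We obtain the lower bounds by rescaling these solutions and placing their data far apart.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sharp}}]
(i) Let $t\ge T_0$ and $\rho\ge1$. Take $v$ from Lemma~\ref{lem:focus} with $T=\rho^2t$, and set $u(s,x)=\rho v(\rho^2s,\rho x)$. Then $u_0$ has frequencies in $[-2\rho,2\rho]$, and
\begin{equation}\label{eq:peak}
\nn{u_0}_\infty\le t^{-1/2},\qquad\nn{P_{>c_0\rho}u(t)}_\infty\ge c_1\rho.
\end{equation}
Bernstein's inequality gives $\nn{u_0}_{C^\alpha}\lesssim t^{-1/2}\rho^\alpha$, and the maximum principle gives $|u_0(z)|\le t^{-1/2}e^{2\rho|\operatorname{Im}z|}$. We choose $\rho=\rho(t)=c\,r(t)$ with a small $c>0$. For large $t$, the datum then satisfies the hypothesis. Jackson's inequality turns \eqref{eq:peak} into \eqref{eq:lower}.

(ii) We use the solutions from (i) with $M$ replaced by a small multiple of $M$. After a translation, the second supremum in \eqref{eq:peak} is attained at $x=0$. By continuity in time, we can cover $[t_0,\infty)$ by countably many compact intervals $U_j\subset[t_0,\infty)$ and find such solutions $u_j$ with
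\[
\big|\big(P_{>c_0\rho(t)}u_j(t)\big)(0)\big|\ge\tfrac12c_1\rho(t)\qquad\text{for all }t\in U_j.
\]
Let $I_j$ be disjoint intervals with centers $y_j$ and lengths $\ell_j$. Set
\[
u_0\coloneqq\sum_j\chi_j\,u_j(0,\cdot-y_j),\qquad\chi_j(z)\coloneqq\pi^{-1/2}\int_{I_j}e^{-(z-y)^2}\,dy.
\]
For each $k$, the sum $\sum_j|\chi_j^{(k)}|$ is bounded on horizontal strips, uniformly in the choice of the intervals. Hence $u_0$ satisfies the hypothesis. By the upper bounds, its solution $u$ is bounded in $C^1$ on compact time intervals, again uniformly in this choice.

On the middle half of $I_j$, we have $|u_0-u_j(0,\cdot-y_j)|\lesssim e^{-\ell_j^2/16}$. By Lemma~\ref{lem:stable}, $u(t,y_j+\cdot)-u_j(t)$ tends to zero boundedly and locally uniformly as $\ell_j\to\infty$. The convergence is uniform in $t\in U_j$ and in the choice of the other intervals. Since $P_{>N}$ is the identity minus a convolution with an integrable kernel, we can choose each $\ell_j$ so large that
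\[
\big|\big(P_{>c_0\rho(t)}u(t)\big)(y_j)\big|\ge\tfrac14c_1\rho(t)\qquad\text{for all }t\in U_j.
\]
Jackson's inequality gives \eqref{eq:lower} for all $t\ge t_0$.
\end{proof}

\appendix

\section{The Lax Pair and the Shift}\label{app:lax}
\noindent
The following computation is due to G\'erard and Kappeler \cite{GK} and G\'erard \cite{Ger}. We repeat it for a general period.

\begin{proof}[Proof of Lemma~\ref{lem:lax}]
Let $B=i(T_{|D|u}-T_u^2)$, and let $u_\pm$ be the parts of $u$ with positive and negative frequencies. We have $[T_v,D]=iT_{v'}$ and $-i|D|u=u_-'-u_+'$. Hence
\[
[B,L_u]=-T_{\partial_x|D|u}+2T_{u_-'}T_u+2T_uT_{u_+'}=-T_{\partial_x(|D|u-u^2)}=\partial_tL_u.
\]
The operator $B$ is skew-adjoint, and it is bounded on every Sobolev space. So the solution of $\partial_tU=BU$ with $U(0)=1$ is unitary, preserves smooth functions, and satisfies $U^*L_uU=L$.

Set $W=Ue^{itL^2}$. Then $W^*L_uW=L$, and on smooth functions $\partial_tW=\widetilde BW$, where
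\[
\widetilde Bf=(B+iL_u^2)f=i\Pi\big(D^2f-D(uf)-uDf+(|D|u)f\big).
\]
This formula shows that $\widetilde B1=0$, so $W1=1$. It also shows that $\Pi S^{-1}\widetilde BS=\widetilde B+i\omega(2L_u+\omega)$. By skew-symmetry, the range of $\widetilde B$ is orthogonal to $1$ and thus lies in $S\cH_+$. Therefore $\widetilde BS-S\widetilde B=i\omega S(2L_u+\omega)$, and
\[
\partial_t(W^*SW)=-i\omega\,W^*SW\,(2L+\omega).
\]
Solving this equation gives $W^*SW=V$. The last claim follows from $\Pi u=-L_u1$.
\end{proof}

\section{Local Stability of Lipschitz Solutions}\label{app:stable}

\begin{lem}\label{lem:stable}
For all $A,T,\eps>0$ there is $\delta>0$ with the following property. Let $u,v$ be solutions with $\nn{u(t)}_{C^1},\nn{v(t)}_{C^1}\le A$ for $|t|\le T$, and let $y\in\R$. If $|u(0,x)-v(0,x)|\le\delta$ for $|x-y|\le1/\delta$, then $|u(t,y)-v(t,y)|\le\eps$ for $|t|\le T$.
\end{lem}

\begin{proof}
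Here constants may depend on $A$ and $T$. Fix a real Schwartz function $\phi$ with $\phi(0)=1$ and frequencies in $[-1,1]$. For $R\ge1$, let $\phi_R(x)=\phi((x-y)/R)$. We claim that
\begin{equation}\label{eq:weight}
\nn{[\phi_R,\partial_x|D|]w}_{L^2(\R)}\lesssim R^{-1/2}\nn w_{C^1}.
\end{equation}
By bounded pointwise approximation, it suffices to treat Schwartz functions $w$. Write $\partial_x|D|=H\partial_x^2$, where $H=-i\operatorname{sgn}D$. Multiplication by $\phi_R$ does not change the sign of any frequency of $w_1=P_{>2/R}w$. Hence
\[
[\phi_R,\partial_x|D|]w_1=-H(2\phi_R'w_1'+\phi_R''w_1),
\]
which obeys \eqref{eq:weight}. For $w_2=P_{\le2/R}w$, both terms of the commutator are $O(R^{-3/2}\nn w_\infty)$ in $L^2$. Indeed, $\phi_Rw_2$ has frequencies in $[-5/R,5/R]$, and the kernel of $\partial_x|D|P_{\le2/R}$ has $L^1$-norm $O(R^{-2})$. This proves \eqref{eq:weight}.

Now let $w=u-v$, $b=u+v$ and $z=\phi_Rw$. Then
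\[
\partial_tz=\partial_x|D|z-\partial_x(bz)+\phi_R'bw+[\phi_R,\partial_x|D|]w.
\]
On $[-T,T]$ we have $z\in L^\infty H^1$ and $\partial_tz\in L^\infty H^{-1}$, so we may pair this equation with $z$. The first term on the right contributes zero, and the second contributes $-\frac12\int(\partial_xb)z^2$. The last two terms are $O(R^{-1/2})$ in $L^2$. Gronwall's inequality gives
\[
\nn{z(t)}_{L^2}\lesssim\nn{z(0)}_{L^2}+R^{-1/2}\qquad\text{for }|t|\le T.
\]
Since $z(t)$ is uniformly Lipschitz, $|w(t,y)|^3=|z(t,y)|^3\lesssim\nn{z(t)}_{L^2}^2$. We first take $R$ large. Then we take $\delta$ small, which makes $\nn{z(0)}_{L^2}$ as small as we wish.
\end{proof}

\end{document}
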